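\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theon}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{question}[theo]{Question}
\def\M{\mathcal M}\def\X{\mathfrak X}\def\O{\mathcal O}\def\Y{\mathcal Y}
\def\L{\mathcal L}\def\V{\mathcal V}\def\g{\mathfrak g}
\def\fS{\mathfrak S}\def\fA{\mathfrak A}\def\fB{\mathfrak B}\def\fC{\mathfrak C}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}\def\D{\mathbb D}
\def\sp{\mathrm{sp}}\def\gr{\mathrm{gr}}\def\Ad{\mathrm{Ad}}
\def\Ainf{A_{\mathrm{inf}}}\def\BdR{\mathbb B_{\mathrm{dR}}}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}

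\begin{document}

\title{The N\'eron property of Rapoport--Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a Rapoport--Zink space and $\X$ a formally smooth formal scheme, locally formally of finite type over $\O_K$. We prove that every morphism $\X_\eta\to\M_\eta$ extends to $\X$ if the absolute ramification index of $K$ is at most $p-1$, and that this bound is optimal. This removes the hypothesis from Fargues' minimality theorem. The proof works for all reductive groups and all primes. For any normal affine $\X$ we show that the morphism extends after a blow-up. The main tool is a $p$-adic Schwarz lemma.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\M$ be an unramified Rapoport--Zink space of PEL type, and let $\X$ be formally smooth and locally formally of finite type over $\breve\Z_p$. Fargues proved that $f:\X_\eta\to\M_\eta$ extends to $\X$ if and only if $f^*\mathcal E^+$ is locally free on $|\X|$, where $\mathcal E^+$ is the $\O^+$-module given by the Lie algebra of the universal group (\cite{Fa} th.~5.6). We show that {\it this condition always holds}. The rigid space $\M_\eta$ therefore determines $\M$, with no additional datum. We also find the exact range of ramification in which this is true, and we treat arbitrary normal $\X$.

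\subsection*{Contents of the sections}

Section \ref{s1} recalls the $(G,\mu)$-apertures of Gardner and Madapusi \cite{GM}, which play the role of $p$-divisible groups with $G$-structure. Our results concern any formal scheme $\M$ carrying a {\it positive} aperture, that is, one whose Hodge line bundle has positive degree on complete curves. Rapoport--Zink spaces of EL or PEL type are examples, with no restriction on the ramification or on the parahoric level. So are the completed integral models of Shimura varieties of Hodge type (example \ref{ex}).

In section \ref{s2} we extend Fargues' criterion to every normal $\X$, with a line bundle in place of $\mathcal E^+$ (th.~\ref{crit}). This covers the parahoric and global cases raised in \cite{Fa} (rem.~5.12 and question 5.13).

Section \ref{s3} contains the main new ingredient: {\it a morphism from an annulus $\rho<|T|<1$ to $\M_\eta$ has constant reduction near the outer boundary} (th.~\ref{annulus}). For the behaviour of such morphisms at a puncture, see \cite{OSZ} and \cite{OP}.

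Section \ref{s4} proves a purity statement over $\O_K[[T]]$ for every reductive group. For $p$-divisible groups this purity is due to Vasiu and Zink \cite{VZ}.

The main theorem is proved in section \ref{s5}.

\begin{theon}[th.~\ref{main} and prop.~\ref{sharp}]
Let $K|\breve\Q_p$ be finite of degree $e$.
\begin{enumerate}
\item Suppose $e\le p-1$. Let $\M$ carry a positive aperture, and let $\X$ be formally smooth and locally formally of finite type over $\O_K$. Then
$$\Hom(\X,\M)=\Hom(\X_\eta,\M_\eta).$$
\item If $e\ge p$, this fails for $\X=\Spf\O_K[[T]]$ and some Rapoport--Zink space for $\mathrm{GL}_h$.
\end{enumerate}
\end{theon}

Results of this kind are known when the source is of finite type. One has the purity theorems of \cite{VZ} and \cite{GV}, and the theorem of Liu and Moon \cite{LM} on crystalline representations for $e<p-1$. For $p>3$, Madapusi and Youcis extend pointwise crystalline maps from smooth schemes over an unramified base to integral canonical models (\cite{MY} th.~B). The difficulty here is that $\X$, like $\M$ itself, need not be $p$-adic. Then $\X_\eta$ is not quasi-compact and Raynaud's theory gives no model of $f$. For $\X=\Spf\O_K[[T]]$ one is given neither a representation of $\pi_1(\O_K[[T]][1/p])$ nor any object at the generic point of the special fibre, so purity does not apply. The proof runs as follows.
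\begin{itemize}
\item One reduces to the case where $\X_\eta$ is an open disc.
\item The Hodge--Tate filtration splits with uniform bounds on a perfectoid cover. This bounds the Hodge norm near the boundary.
\item Since $K$ is discretely valued, the bound forces $f$ to have constant reduction near the boundary.
\item This supplies the missing data, and purity concludes.
\end{itemize}

Conjecture 5.11 of \cite{Fa} asks for an extension criterion on the expected model of any unramified local Shimura variety. It follows, with an empty condition, whenever this model is a moduli space of apertures with a quasi-isogeny, and also for the models of abelian type with $p>2$. We do not construct the model for the remaining local data; a construction by Lee and Madapusi is announced in \cite{GM}.

The last result has no smoothness or ramification hypothesis.

\begin{theon}[th.~\ref{blowup}]
Let $\M$ be a Rapoport--Zink space, and let $\X=\Spf A$ be normal, flat and formally of finite type over $\breve\Z_p$. Every morphism $\X_\eta\to\M_\eta$ extends to the completion of a projective modification of $\Spec A$ which is an isomorphism over $A[1/p]$.
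\end{theon}

\section{Reminders on formal schemes and apertures}\label{s1}

Let $k$ be algebraically closed of characteristic $p$, $W=W(k)$ and $K_0=W[1/p]$. For Rapoport--Zink spaces we take $k=\overline{\mathbb F}_p$. The formal schemes $\X$ and $\M$ are always locally formally of finite type over $W$, and ``normal'' includes flat over $W$. We view $\X_\eta$ as an adic space. The tube of a closed point $x$ is $]x[\,=(\Spf\widehat\O_{\X,x})_\eta$.

If $\X$ is flat, each closed point lifts to a classical point, and a morphism $\X\to\M$ is determined by its generic fibre. If $\X$ is normal then $\sp_*\O^+_{\X_\eta}=\O_\X$ (\cite{dJ} th.~7.4.1); in particular its tubes are connected. A line bundle $\L$ on $\M$ defines an invertible $\O^+$-module $\L^+$ on $\M_\eta$, hence a norm at each point of rank one.

\subsection{Apertures}
Let $G$ be reductive over $\Z_p$, with Lie algebra $\g$, and let $\mu$ be a minuscule cocharacter of $G_W$. Write $\g_W=\g_{-1}\oplus\g_0\oplus\g_1$ and $d=\operatorname{rk}\g_1$.

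Let $(B,I)$ be a bounded prism over $W$ with $I=(\xi)$. A {\it Breuil--Kisin torsor} over $B$ is a $G$-torsor $P$ with an isomorphism $\Phi:\varphi^*P[1/\xi]\to P[1/\xi]$ which lies flat locally in $G(B)\mu(\xi)G(B)$. If $B$ is local and $P$ is trivialized, no localization is needed, since $G(B)$ is transitive on the $B/I$-points of a flag variety. A representation $\Lambda$ of $G$ gives a module $M=P\times^G\Lambda$. The images of the $M\cap I^{-i}\Phi(\varphi^*M)$ form an increasing filtration of $M/IM$ by direct summands, with graded pieces $\gr_i$.

Gardner and Madapusi construct $p$-adic formal Artin stacks $\mathrm{BT}^{G,\mu}_n$ (\cite{GM} th.~D). An {\it aperture} on a formal scheme is a morphism to $\varprojlim_n\mathrm{BT}_n^{G,\mu}$. For $G=\mathrm{GL}_h$ and $\mu$ of weights $0,1$, apertures are $p$-divisible groups (\cite{GM} th.~A). We use only the following properties, for which see also \cite{Bh} and \cite{Ito}. The sign and Frobenius twist of $\mu$ are normalized so that (A1) holds.
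\begin{itemize}
\item[(A1)] An aperture over a $p$-complete ring $S$ gives a Breuil--Kisin torsor over each $(B,I)$ with a map $S\to B/I$, compatibly with base change.
\item[(A2)] It gives Hodge bundles $\gr^i(\Lambda)$ over $S$, and functorial isomorphisms $\gr_i\simeq\gr^i(\Lambda)\otimes_S(I/I^2)^{\otimes-i}$ for perfect prisms.
\item[(A3)] If $S$ is a complete noetherian local $W$-algebra with residue field $k$, apertures over $S$ are the same for the $\mathfrak m$-adic and for the $p$-adic topology. This is the effectivity of formal objects of an algebraic stack.
\end{itemize}
The {\it Hodge line bundle} of an aperture is $\omega=\det\gr^1(\g)=\gr^d(\wedge^d\g)$.

\begin{defi}
A line bundle on $\M$ is {\it positive} if it has positive degree along every non-constant morphism from a smooth projective connected $k$-curve to $\M$. An aperture on $\M$ is positive if $\omega$ is.
\end{defi}

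Positivity is preserved by pullback along morphisms with finite fibres. By spreading out, it is also preserved by extension of $k$.

\begin{prop}\label{pos}
Let $\M$ carry an aperture. Suppose that, functorially in perfect $k$-algebras $S$ over $\M$, the pair $(P,\Phi)$ is identified over $W(S)[1/p]$ with $(G,b\varphi)$ for a fixed $b\in G(K_0)$. If the resulting map from $\M_{\rm red}^{\rm perf}$ to the Witt vector affine Grassmannian of $G$ has finite fibres, the aperture is positive.
\end{prop}
\begin{proof}
Bhatt and Scholze attach to two lattices a line bundle $\det(M:M')$. It is multiplicative in chains and equals $\det(M/M')$ if $pM\subset M'\subset M$. For a constant lattice $M_0$, the bundle $\lambda(M)=\det(M_0:M)$ is ample on Schubert varieties (\cite{BS1} th.~5.7 and 8.3). Take $\Lambda=\g$ and $M'=b\varphi^*M$. Then
$$\lambda(M)^{p-1}\simeq\det(M:M')=\det\gr^1(\g)\otimes\det\gr^{-1}(\g)^{-1}=\omega^2.$$
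By the Cartan decomposition, the map of affine Grassmannians induced by $\Ad$ has finite fibres on each finite union of Schubert varieties. The result follows.
\end{proof}

\begin{exem}\label{ex}
(1) The proposition applies to the space $\M(\mathbb H)$ of deformations by quasi-isogeny of a $p$-divisible group $\mathbb H$ (\cite{RZ} th.~2.16). Let $H$ be the universal group. The same computation with Dieudonn\'e modules shows that $\det\omega_H$ and $\det\omega_{H^D}$ are positive.

Let $\mathcal A_g$ be a fine moduli scheme of principally polarized abelian varieties with level structure prime to $p$. The polarized group $\mathbb H\times\mathbb H^D$ is isogenous to the group of a point of some $\mathcal A_g$ \cite{Oo}. Uniformization (\cite{RZ} ch.~6) then gives a morphism $\M(\mathbb H)\to\mathcal A_g$. It pulls the ample Hodge bundle back to the positive bundle $\det\omega_H\otimes\det\omega_{H^D}$.

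(2) Every Rapoport--Zink space of EL or PEL type (\cite{RZ} th.~3.25) maps with finite fibres to some $\M(\mathbb H)$: take the product of the groups in one period of the chain. It inherits all the properties in (1). For $p>2$ so do the unramified spaces of Hodge type \cite{Kim}. So do those of abelian type \cite{Sh}, whose connected components are components of spaces of Hodge type.

(3) The $p$-adic completion of any scheme finite over $\mathcal A_{g,W}$ carries a positive aperture. This includes the usual integral models of Shimura varieties of PEL or Hodge type.
\end{exem}

\subsection{The \'etale realization}
From now on $\Lambda=\wedge^d\g$; its weights lie in $[-d,d]$. Let $(S,S^+)$ be an affinoid perfectoid $K_0$-algebra and $P$ a Breuil--Kisin torsor over $\Ainf(S^+)$. Its restriction to $W(S^\flat)$ corresponds to a $G(\Z_p)$-local system. Let $\mathbb L$ be the $\Z_p$-local system attached to $\Lambda$. We put
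$$\V=\big(M/IM\otimes(I/I^2)^{\otimes d}\big)[1/p].$$
This is a filtered vector bundle on $\Spa(S,S^+)$, normed at each point of rank one by the displayed lattice. If $P$ comes from an aperture, the top graded quotient of $\V$ is the pullback of $\omega$, with its norm.

The next lemma is well known; compare \cite{BMS} lemma 4.26.

\begin{lemma}\label{etale}
There is a canonical isomorphism $M\otimes\BdR^+\simeq\mathbb L\otimes\BdR^+$. Modulo $I$, the norms defined by $M$ and by $\mathbb L$ differ by a factor at most $c_0=|\zeta_p-1|^{-d}$.
\end{lemma}
\begin{proof}
Working pro-\'etale locally, we may assume that $M$ and $\mathbb L$ are trivial and that $S^\flat$ contains $\epsilon=(1,\zeta_p,\dots)$. Put $\nu=[\epsilon^{1/p}]-1$ and $\xi=\varphi(\nu)/\nu$. Let $F$ be the matrix of $\Phi$ and $X$ the matrix of a basis of $\mathbb L$, so that $F\varphi(X)=X$.

The matrices $\xi^dF^{\pm1}$ are integral. Hence each of $y=\nu^dX^{\pm1}$ satisfies $\varphi(y)=\ell(y)$ for a linear map $\ell$ with integral coefficients. Let $\varpi\in S^\flat$ be a pseudo-uniformizer. Modulo any power of $p$, the element $[\varpi]^Ny$ is integral for some $N$, and the equation shows that $[\varpi]^{N/p}y$ is integral too. Iterating, $y$ has entries in $W(S^{\flat\circ})$. Since $\nu\equiv\zeta_p-1$ modulo $I$, both assertions follow.
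\end{proof}

We obtain a lattice $\Xi=\Phi(\varphi^*M)\otimes\BdR^+$ in $\mathbb L\otimes\BdR$. When $S$ is an algebraically closed field and $S^+=\O_S$, the functor $(M,\Phi)\mapsto(\mathbb L,\Xi)$ is fully faithful, by a theorem of Fargues (\cite{BMS} th.~4.28, applied to $\varphi^*M$).

\section{An extension criterion over normal bases}\label{s2}

\begin{theo}\label{crit}
Let $\L$ be a positive line bundle on $\M$, let $\X$ be normal, and let $f:\X_\eta\to\M_\eta$. The following are equivalent:
\begin{enumerate}
\item $f$ extends to $\X\to\M$;
\item $f^*\L^+$ is free over the generic fibres of an open cover of $\X$;
\item on each tube $]x[$, some positive power of $f^*\L^+$ is trivial;
\item $\sp\circ f$ is constant on the classical points of each tube.
\end{enumerate}
\end{theo}

Ampleness of the Hodge bundle is already used in \cite{Fa}, to prove a continuity statement. The implication (4)$\Rightarrow$(1) is a variant of a theorem of Louren\c co (\cite{SW} th.~18.4.2).

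\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. We use the following construction. Let $\Spf A\to\X$ be a connected affine open or the completion at a closed point. Let $(t_i)$ generate the largest ideal of definition of $A$, and let $\X_n$ be the $p$-adic completion of $\Spec A[t_i^n/p]_i$. The affinoids $\X_{n,\eta}$ form an increasing open cover of $(\Spf A)_\eta$. By Raynaud's theorem, $f$ extends to $g_n:\Y_n\to\M$ for a normalized admissible blow-up $\Y_n\to\X_n$.

(3)$\Rightarrow$(4). Take $A=\widehat\O_{\X,x}$. Since $\Y_{n+1}$ is normal, a power of $g_{n+1}^*\L$ is trivial. So $g_{n+1}$ contracts every complete curve. Now all of $\X_{n,\eta}$ specializes to the closed point of $\X_{n+1}$ where the $t_i$ and the $t_i^{n+1}/p$ vanish. The fibre of $\Y_{n+1}$ over this point is projective, so its image in $\M$ is a finite set of closed points. The continuous map $\sp\circ f$ is thus locally constant on each $\X_{n,\eta}$. It is constant on the connected space $]x[$.

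(4)$\Rightarrow$(1). We may assume $\X=\Spf A$ connected. We are given a map $\bar f:\X(k)\to\M(k)$, and we first show that it is continuous. The closed subscheme $Z_n\subset\X_n$ defined by the $t_i$ and the $t_i^n/p$ is a closed subscheme of $\X_{\rm red}$. Let $\zeta$ be a generic point of $\X_{\rm red}$. Choose a discrete valuation ring of $\Frac A$ dominating $A_\zeta$. For large $n$ its maximal ideal contains the $t_i^n/p$, so $\zeta\in Z_n$. Hence $Z_n=\X_{\rm red}$ for large $n$.

The inverse image $Z'$ of $Z_n$ in $\Y_n$ then gives a proper surjection $q:Z'\to\X_{\rm red}$. Lifting closed points of $\Y_n$ to classical points, we see that $\bar f\circ q=g_n$ on $Z'(k)$. Since $q$ is closed and surjective, $\bar f$ is continuous.

We may therefore assume that $\bar f$ lands in an affine open $\Spf B\subset\M$. Then so does every $g_n$, and $f$ gives a homomorphism $B\to\O^+(\X_\eta)=A$. An ideal of definition of $B$ is sent to functions vanishing at all closed points, so this homomorphism is continuous.
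\end{proof}

For Rapoport--Zink spaces one may take $\L=\det\omega_H$. Thus only $\det\mathcal E^+$ matters in Fargues' criterion.

\section{A Schwarz lemma on annuli}\label{s3}

Let $K|K_0$ be finite with uniformizer $\pi$. Put $C=\widehat{\overline K}$ and $\Gamma=\mathrm{Gal}(\overline K|K)$. Let $\A(r,r')$ be the annulus $r<|T|<r'$ over $K$, and $\eta_r$ the Gauss point of radius $r$. We call $r$ {\it irrational} if $r\notin p^\Q$.

Let $\M$ carry a positive aperture, and let $f:\A(\rho,1)\to\M_\eta$ with $0\le\rho<1$. We write $\|\cdot\|_r$ for the norm of $f^*\omega$ at $\eta_r$. Since $K$ is discretely valued, $f^*\omega$ has a nowhere vanishing section $s_0$ (Lazard). Put
$$\tau(r)=-\log\|s_0\|_r .$$

\begin{lemma}\label{slopes}
The function $\tau$ is convex and piecewise affine in $\log r$. Its pieces are of the form $a\log r+b$ with $a\in\Z$ and $b\in\Z\log|\pi|$. If $\tau$ is affine in $\log r$ on $(r_0,r_1)$, then $\sp\circ f$ is constant on the classical points of $\A(r_0,r_1)$.
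\end{lemma}
\begin{proof}
It suffices to work on a closed subannulus with radii $r_0<r_1$ in $p^\Q$. After a finite extension of $K$, it has a semistable model $\Y$ on which $f$ extends to $g:\Y\to\M$ \cite{BL}. The skeleton is a finite tree containing the segment $[\eta_{r_0},\eta_{r_1}]$. Each vertex $v$ other than the two ends of this segment corresponds to a projective line $Y_v$.

On the tube of a node, $g^*\omega$ is trivial and $s_0$ is a unit. So $-\log\|s_0\|$ is affine on each edge. On the segment its pieces are $a\log r+b$ with $a\in\Z$ and $b\in\Q\log p$. For irrational $r$, the norm $\|s_0\|_r$ lies in the value group $r^\Z|\pi|^\Z$ of the point $\eta_r$ over $K$. This forces $b\in\Z\log|\pi|$.

A scalar multiple of $s_0$ reduces to a non-zero rational section of $g^*\omega|_{Y_v}$. Its divisor is supported at the nodes, with multiplicities equal to the outgoing slopes of $-\log\|s_0\|$. So these slopes add up to $\deg g^*\omega|_{Y_v}$. Summing over the subtree where $|T|=r$, we find that the jump of the slope of $\tau$ at $r\in(r_0,r_1)$ is
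$$\sum_{|T(v)|=r}\deg g^*\omega|_{Y_v}\ \ge 0 .$$
If all jumps vanish, $g$ contracts every $Y_v$ with $r_0<|T(v)|<r_1$. The open annulus specializes into the connected union of these lines, or to a single node if there is none. This gives the last assertion.
\end{proof}

\begin{lemma}\label{tate}
Let $j\ne0$. There is a constant $\kappa_j\ge1$ with the following property. If $V$ is a completed orthogonal direct sum of normed lines isomorphic to $C(j)$, then $H^1(\Gamma,V)=0$, and
$$\|v\|\le\kappa_j\sup_{\gamma\in\Gamma}\|\gamma v-v\|\qquad(v\in V).$$
\end{lemma}
\begin{proof}
Tate proved that $H^0(\Gamma,C(j))=H^1(\Gamma,C(j))=0$ (\cite{Ta} \S3.3). So the coboundary is a continuous bijection from $C(j)$ to the Banach space of continuous cocycles, and its inverse is bounded. Apply this to each coordinate. The coordinates of a continuous cocycle with values in $V$ tend to zero uniformly, because $\Gamma$ is compact.
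\end{proof}

\begin{prop}\label{circles}
There is a constant $c$, depending only on $K$ and $d$, such that for every section $s$ of $f^*\omega$ and all irrational radii $\rho<r_0<r_1<r_2<1$,
$$\|s\|_{r_1}\le c\,\max(\|s\|_{r_0},\|s\|_{r_2}).$$
\end{prop}
\begin{proof}
Choose $\alpha,\beta\in p^\Q$ with $\rho<\alpha<r_0$ and $r_2<\beta<1$. Consider the perfectoid annulus with ring
$$S=\Big\{\sum_{a\in\Z[1/p]}c_aT^a\ :\ c_a\in C,\ |c_a|\max(\alpha^a,\beta^a)\to0\Big\}.$$
The group $\Gamma$ acts on the coefficients, over $\A(\rho,1)$. For small rational opens $U\subset\Spa(S,S^\circ)$, the map $f$ gives $\Spf\O^+(U)\to\M$. The resulting bundles $\V$ glue to a finite projective $S$-module $V$. Functoriality, applied to $\underline\Gamma\times\Spa(S,S^\circ)$, gives a continuous semilinear action of $\Gamma$ on $V$. By (A2) there is an exact sequence
$$0\to N\to V\to f^*\omega\otimes S\to0,$$
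where $N$ is filtered with graded pieces $f^*\gr^{d-j}(\Lambda)\otimes S(j)$ for $1\le j\le2d$. Each piece is a direct summand of a power of $S(j)$. So $H^1(\Gamma,N)=0$ by lemma \ref{tate}, and $s$ lifts to an invariant element $\tilde s\in V$.

We claim that, for irrational $r\in(\alpha,\beta)$,
\begin{equation}\label{lift}
\|s\|_r\le\|\tilde s\|_r\le\kappa\|s\|_r,\qquad\kappa=\kappa_1\cdots\kappa_{2d}.
\end{equation}
The first inequality is clear. The completion $S_r$ of $S$ for the Gauss norm of radius $r$ is a field, because each non-zero series has a unique dominant term. It is the completed orthogonal sum of the lines $CT^a$. The Hodge bundles have bases over the valuation ring of $\eta_r$, and these bases are fixed by $\Gamma$. So lemma \ref{tate} applies to the graded pieces of $N_r=N\otimes S_r$, with their induced norms.

The inequality of that lemma passes to extensions, with the product of the constants: given a vector, lift its image in the quotient to a vector of the same norm, and apply the inequality for the subobject to the difference. So it holds on $N_r$ with constant $\kappa$. Now let $y\in V\otimes S_r$ be a lift of $s$ with $\|y\|=\|s\|_r$. Then $v=\tilde s-y$ lies in $N_r$, and $\|\gamma v-v\|=\|\gamma y-y\|\le\|s\|_r$. This proves \eqref{lift}.

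Let $S'$ be the completed union of a tower of finite \'etale covers of $S$ trivializing $\mathbb L$. For $h\in S'$, let $m_h(r)$ be the supremum of $|h|$ over the points lying above the Gauss point of radius $r$. Suppose that $h$ comes from a finite level, with characteristic polynomial $X^n+\sum a_iX^{n-i}$. Then $m_h(r)=\max_i|a_i|_r^{1/i}$, and therefore
$$m_h(r_1)\le\max(m_h(r_0),m_h(r_2)).$$
By density this holds for all $h\in S'$. Apply it to the coordinates of $\tilde s$ with respect to a basis of $\mathbb L$ and a generator of $I/I^2$ over $\O_C$. With lemma \ref{etale} and \eqref{lift}, we get the result for $c=c_0^2\kappa$.
\end{proof}

\begin{theo}\label{annulus}
There is $\rho'<1$ such that $\sp\circ f$ is constant on the classical points of $\A(\rho',1)$.
\end{theo}
\begin{proof}
Fix irrational radii $r_0<r_1$. Choose an integer $a$ so large that $s=T^as_0$ satisfies $\|s\|_{r_1}>c\|s\|_{r_0}$. By proposition \ref{circles}, $\|s\|_r\ge c^{-1}\|s\|_{r_1}$ for all irrational $r>r_1$. So $\tau$ is bounded above near $1$.

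By convexity, the constant terms $b$ of the affine pieces of $\tau$ are at most $\lim_{r\to1}\tau(r)<\infty$. At each break the slope increases and $\log r<0$, so $b$ increases strictly. Since $b\in\Z\log|\pi|$, there are only finitely many breaks beyond $r_1$. We conclude by lemma \ref{slopes}.
\end{proof}

\section{Purity for Breuil--Kisin torsors}\label{s4}

In this section $e=[K:K_0]\le p-1$. The extension is tame, so we can choose $\pi$ with $\pi^e=p$. Put $E=u^e-p$ and
$$\fS=W[[T,u]],\qquad\fA=\fS[1/u]^\wedge_p,\qquad\fB=\fS[1/T]^\wedge_{(p,u)},\qquad\fC=\fB[1/u]^\wedge_p,$$
with $\varphi(T)=T^p$ and $\varphi(u)=u^p$. Then $\fS/E=R:=\O_K[[T]]$ and $\fB/E=\O_L$, where $L$ is the completion of $\Frac R$ for the Gauss norm. An index $n$ denotes reduction modulo $p^n$. We have $\fA_n\cap\fB_n=\fS_n$ inside $\fC_n$.

\begin{prop}\label{purity}
Let $P_\fA$ be a $G$-torsor over $\fA$ with an isomorphism $\varphi^*P_\fA\simeq P_\fA$. Let $P_\fB$ be a Breuil--Kisin torsor over $(\fB,(E))$. Suppose given an isomorphism between them over $\fC$, compatible with Frobenius. Then these data come from a Breuil--Kisin torsor over $(\fS,(E))$.
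\end{prop}

Gluing of this type is used for modules in \cite{LM} and \cite{DLMS}. The idea of letting Frobenius act on an obstruction supported at the closed point comes from \cite{VZ}. Since $G$ need not have a faithful representation of weights $0,1$, we argue in the group itself.

Modulo $p$, the two torsors glue to a torsor on the punctured spectrum of $k[[T,u]]$ (Beauville--Laszlo). It extends over the closed point because $G$ is reductive (\cite{CTS} th.~6.13), so it is trivial. Lift a trivialization to $P_\fA$ and to $P_\fB$. The data become
$$F_\fA\in G(\fA),\qquad F_\fB\in G(\fB)\mu(E)G(\fB),\qquad g\in G(\fC),\qquad F_\fA=gF_\fB\varphi(g)^{-1},$$
with $g\equiv1\bmod p$. Let $\bar F$ be the common reduction of $F_\fA$ and $F_\fB$. We write $1+p^nY$, with $Y\in\g(\fC_1)$, for the elements of the kernel of $G(\fC_{n+1})\to G(\fC_n)$.

\begin{lemma}\label{kill}
Let $n\ge1$ and suppose $g\equiv1\bmod p^n$. Suppose that $F_\fB=F'(1+p^nY)$ in $G(\fC_{n+1})$, with $F'\in G(\fA_{n+1})$ and $Y\in u^{-e}\g(\fB_1)$. Then one can achieve $g\equiv1\bmod p^{n+1}$ without changing the trivializations modulo $p^n$.
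\end{lemma}
\begin{proof}
Write $g=1+p^nX$ and $F_\fA=F'(1+p^nZ)$, with $Z\in\g(\fA_1)$. Then $Z=\Ad(\bar F^{-1})X+Y-\varphi(X)$. The endomorphism $\Psi=u^e\Ad(\bar F^{-1})$ has coefficients in $\fA_1\cap\fB_1=\fS_1$. So the class $x$ of $X$ in
$$\g\otimes\fC_1/(\fA_1+\fB_1)=\bigoplus_{i,j\ge1}\g_k\,T^{-i}u^{-j}$$
satisfies $u^e\varphi(x)=\Psi x$. Suppose $x\ne0$, and let $i\ge1$ be its pole order in $T$. The right side has pole order at most $i$. The left side has pole order $pi$, since $pj>e$ for all $j\ge1$. This is absurd. So $X\in\g(\fA_1)+\g(\fB_1)$, which is the assertion.
\end{proof}

Let $Q^\pm$ be the parabolic subgroup with Lie algebra $\mathfrak q^\pm=\g_0\oplus\g_{\pm1}$. The unipotent radical of $Q^+$ is the vector group $\g_1$; we write its points as $\exp z$. Let $B$ be a local $W$-algebra, $\xi$ a non-zero-divisor in its maximal ideal, and $a\in G(B)$. We use the standard equivalence
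\begin{equation}\label{parab}
\mu(\xi)^{\pm1}a\,\mu(\xi)^{\mp1}\in G(B)\iff a\bmod\xi\in Q^\pm .
\end{equation}

\begin{lemma}\label{tangent}
Let $x\in G(\fB_{n+1})\mu(E)G(\fB_{n+1})$ be congruent to $\mu(E)$ modulo $p^n$, with $n\ge1$. Then $x=\mu(E)(1+p^nY)$ with $Y\in u^{-e}\g_1(\fB_1)\oplus\mathfrak q^-(\fB_1)$. If moreover $x\in G(\fA_{n+1})$, then $x=a\mu(E)b$ with $a,b\in G(\fS_{n+1})$ congruent to $1$ modulo $p^n$.
\end{lemma}
\begin{proof}
Write $x=a\mu(E)b$ over $\fB_{n+1}$. By \eqref{parab}, $a$ lies in $Q^-$ modulo $(p^n,E)$. Using the big cell, write $a=\exp(p^nz)a'$ with $a'\in Q^-$ modulo $E$. By \eqref{parab} again, $x=\mu(E)\exp(p^nE^{-1}z)b'$ with $b'\in G(\fB_{n+1})$, and necessarily $b'\equiv1\bmod p^n$. This is the first assertion. If $x\in G(\fA_{n+1})$, then $Y\in u^{-e}\g_1(\fS_1)\oplus\mathfrak q^-(\fS_1)$. It remains to move the first component to the left of $\mu(E)$.
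\end{proof}

\begin{lemma}\label{first}
We have $\bar F\in G(\fS_1)\mu(u^e)G(\fS_1)$.
\end{lemma}
\begin{proof}
Let $x=a\mu(u^j)b\in G(\fA_1)$, with $a,b\in G(\fB_1)$ and $j\ge1$. As $G/Q^-$ is proper, there is $h\in G(k[[T]])$ with $h^{-1}a\in Q^-$ modulo $u$. By \eqref{parab}, $\mu(u)^{-1}h^{-1}x$ lies in $G(\fA_1)\cap G(\fB_1)\mu(u^{j-1})G(\fB_1)$. By induction,
$$\bar F=h_1\mu(u)h_2\cdots h_e\mu(u)h_{e+1},\qquad h_i\in G(\fS_1).$$
This settles the case $e=1$. We may therefore assume that $p$ is odd.

Lift the $h_i$ to $G(\fS_2)$, and let $F'\in G(\fA_2)$ be the corresponding product. It defines a $W_2((T))$-point of the affine Grassmannian of $G_W$ in the variable $u$. This point lies in the Schubert scheme of $e\mu$, because the $e$-fold convolution morphism factors through that scheme. Its reduction lies in the open orbit, hence so does the point itself.

Write $F_\fB=a\mu(E)b$. By formal smoothness of the orbit map,
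$$F'=a(1+p\alpha)\,\mu(u^e)\,(1+p\beta)b,\qquad\alpha,\beta\in\g(\fB_1).$$
Put $\delta=(\mathrm{Lie}\,\mu)(1)\in\g_0$. Modulo $p^2$ we have $\mu(E)=\mu(u^e)(1-pu^{-e}\delta)$. Hence $F_\fB=F'(1+pY)$, where
\begin{equation}\label{Y}
Y=-\Ad(b^{-1})\big(\beta+\Ad(\mu(u^{-e}))\alpha+u^{-e}\delta\big)\in u^{-e}\g(\fB_1).
\end{equation}
By lemma \ref{kill} we may assume $g\equiv1\bmod p^2$. Repeat the computation \eqref{Y} in the new trivializations. Now $Y\in\g(\fA_1)$, so $u^eY\in\g(\fS_1)$.

Let $\theta\in\g(R/p)$ be the class of $-u^eY$ modulo $u^e$, and let $\alpha_1$ be the component of $\alpha$ in $\g_1$. Over the ring $\O_L/p$, which contains $R/p$,
$$\theta=\Ad(b^{-1})(\delta+\alpha_1)=\Ad\big(b^{-1}\exp(-\alpha_1)\big)\delta.$$
Hence $(\operatorname{ad}\theta)^3=\operatorname{ad}\theta$. Since $p$ is odd, the sum of the eigenspaces for $0$ and $1$ is a direct summand of $\g(R/p)$. It becomes $\Ad(b^{-1})\mathfrak q^+$ over $\O_L/p$.

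The stabilizer of $\mathfrak q^+$ in $G_k$ contains $Q^+$. Its Lie algebra is $\mathfrak q^+$, because $\delta\in\mathfrak q^+$. So it equals $Q^+$, and $(G/Q^+)_k$ is a closed subscheme of the Grassmannian of $\g_k$. Therefore the point $b^{-1}Q^+$ of $(G/Q^+)(\O_L/p)$ is defined over $R/p$. Choose $b_0\in G(\fS_1)$ with $bb_0^{-1}\in Q^+$ modulo $u^e$. By \eqref{parab}, $\bar F=a_0\mu(u^e)b_0$ with $a_0\in G(\fB_1)\cap G(\fA_1)=G(\fS_1)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{purity}]
Suppose that $g\equiv1$ and $F_\fB\equiv a\mu(E)b$ modulo $p^n$, with $a,b\in G(\fS)$. This holds for $n=1$ by lemma \ref{first}. The first part of lemma \ref{tangent}, applied to $a^{-1}F_\fB b^{-1}$, allows us to use lemma \ref{kill} with $F'=a\mu(E)b$. We may thus assume $g\equiv1\bmod p^{n+1}$. Then $F_\fB\equiv F_\fA\bmod p^{n+1}$, and the second part of lemma \ref{tangent} gives the hypothesis for $n+1$. Nothing has changed modulo $p^n$, so the process converges. In the limit $g=1$ and $F_\fA=F_\fB\in G(\fS)\mu(E)G(\fS)$.
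\end{proof}

\section{Extension of morphisms}\label{s5}

\subsection{The N\'eron property}

Let $\D=(\Spf R)_\eta$ be the open unit disc over $K$, where $R=\O_K[[T]]$.

\begin{prop}\label{disc}
Suppose $e\le p-1$, and let $\M$ carry a positive aperture. For every $f:\D\to\M_\eta$, the map $\sp\circ f$ is constant on classical points.
\end{prop}
\begin{proof}
By theorem \ref{annulus}, this holds on $\A(|\pi|^{1/l},1)$ for some $l\ge1$. This annulus is the generic fibre of the regular local ring $R'=R[[z]]/(T^lz-\pi)$. By theorem \ref{crit} we get a morphism $\Spf R'\to\M$. By (A3) we get an aperture over $R'$ for the $p$-adic topology.

{\it Adding the boundary.} Let $\tilde R$ be the $p$-adic completion of $R[\pi^{1/p^\infty},T^{1/p^\infty}]$, and $\tilde L$ the completion of $L(\pi^{1/p^\infty},T^{1/p^\infty})$. The perfections of the prisms $\fS$ and $\fB$ are $\Ainf(\tilde R)$ and $\Ainf(\O_{\tilde L})$, and $\tilde R\to\tilde L$ is injective. Consider the affinoid perfectoid space $Z=\Spa(\tilde R[1/p],\tilde R)$, for the $p$-adic topology. It is covered by
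$$Z_1=\{|T|^{l+1}\le|\pi|\}\qquad\text{and}\qquad Z_2=\{|\pi|\le|T|^{l+1}\}.$$
The first is a perfectoid closed disc lying over $\D$. So $f$ gives apertures over $\O^+(U)$ for small rational opens $U\subset Z_1$. On $Z_2$ we have $|\pi/T^l|\le|\pi|^{1/(l+1)}$. So $z\mapsto\pi/T^l$ defines $R'\to\O^+(Z_2)$, and hence an aperture over $\O^+(Z_2)$. On $Z_1\cap Z_2$ this map is continuous for the maximal ideal of $R'$, so the two constructions agree there.

By gluing we obtain on all of $Z$ a $G(\Z_p)$-local system, a normed filtered bundle $\V$, and a lattice $\Xi\subset\mathbb L\otimes\BdR$. The lattice corresponds to a finite projective $\BdR^+(Z)$-module (\cite{SW} cor.~17.1.9).

{\it Applying purity.} \'Etale $\varphi$-modules over $\fA$ are tensor equivalent to $\Z_p$-local systems on $Z$. The same holds for $\fC$ and $\Spa\tilde L$ (\cite{BS2} cor.~3.7 and 3.8). Our local system therefore gives a torsor $P_\fA$. The map $R'\to\O_L$ and (A1) give a Breuil--Kisin torsor $P_\fB$. They are identified over $\fC$, since they define the same local system at the point $\Spa\tilde L$ of $Z_2$.

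Proposition \ref{purity} yields a Breuil--Kisin torsor over $\fS$. Its base change to $\Ainf(\tilde R)$ has local system $\mathbb L$. Let $\V'$ and $\Xi'$ be its bundle and its lattice.

{\it Comparing the norms.} The lattices $\Xi$ and $\Xi'$ agree at $\Spa\tilde L$. The map $\BdR(Z)/\BdR^+(Z)\to\BdR(\tilde L)/\BdR^+(\tilde L)$ is injective, as one sees on graded pieces. Hence each lattice contains the other. By the theorem of Fargues recalled after lemma \ref{etale}, the two modules $(M,\Phi)$ then agree at each geometric point of rank one of $Z$. So the isomorphism $\V\simeq\V'$ given by lemma \ref{etale} respects norms and filtrations.

The top graded quotient of $\V'$ comes from a free $R$-module. It follows that the pullback of $f^*\omega$ to $Z_1$ has a generator of norm $1$ everywhere. Let $s_0$ be a nowhere vanishing section of $f^*\omega$ on $\D$. Then there is a unit $h\in\O(Z_1)$ with $\|s_0\|_r=|h|_r$ for $r\le|\pi|^{1/(l+1)}$. Functions on $Z_1$ are series in non-negative powers of $T$. So $|h|_r$ and $|h^{-1}|_r$ are both non-decreasing, and $|h|_r$ is constant.

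By lemma \ref{slopes}, $\sp\circ f$ is constant on the classical points of $\A(0,|\pi|^{1/(l+1)})$. This annulus meets $\A(|\pi|^{1/l},1)$. The value at the origin is the same, because tubes are open.
\end{proof}

\begin{theo}\label{main}
Let $\M$ carry a positive aperture, and let $K|K_0$ have degree $e\le p-1$. If $\X$ is formally smooth over $\O_K$, every morphism $f:\X_\eta\to\M_\eta$ extends uniquely to a morphism $\X\to\M$.
\end{theo}
\begin{proof}
We check condition (4) of theorem \ref{crit}. We have $\widehat\O_{\X,x}\simeq\O_K[[T_1,\dots,T_n]]$. A classical point of $]x[$ has coordinates $a_i$ in the maximal ideal of $\O_{K'}$, for some finite extension $K'|K$. This extension is totally ramified. So $a_i=h_i(\pi')$ for a uniformizer $\pi'$ and polynomials $h_i\in T\O_K[T]$. The morphism $(h_i):\D\to\,]x[$ joins our point to the origin, and we apply proposition \ref{disc}.
\end{proof}

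The following should be compared with \cite{Fa} cor.~5.10 and th.~5.14, which involve $\mathcal E^+$.

\begin{coro}
Let $\M$ be formally smooth over $W$ with a positive aperture, for instance an unramified Rapoport--Zink space.
\begin{enumerate}
\item $\M$ is final among formally smooth $\X$ over $W$ equipped with a morphism $\X_\eta\to\M_\eta$. In particular $\M_\eta$ determines $\M$.
\item The tubes of the points of $\M(k)$ are the maximal open subspaces of $\M_\eta$ isomorphic over $K_0$ to an open unit polydisc.
\end{enumerate}
\end{coro}
\begin{proof}
The first point restates theorem \ref{main}. For the second, the tubes are disjoint open polydiscs, and by the theorem each open unit polydisc lies in one of them.
\end{proof}

The bound on $e$ is optimal. This comes from the example of Raynaud and Gabber, as generalized by Vasiu and Zink.

\begin{prop}\label{sharp}
If $e\ge p$, there are a $p$-divisible group $\mathbb H$ and a morphism $\D\to\M(\mathbb H)_\eta$ which does not extend to $\Spf R$.
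\end{prop}
\begin{proof}
Let $U$ be the punctured spectrum of $R$. By \cite{VZ} (proof of th.~28) and Cartier duality, there is a homomorphism $B\to B'$ of finite flat commutative $p$-group schemes over $R$ which is a closed immersion over $U$ but not over $R$. Embed $B'$ in a $p$-divisible group $H$ (\cite{BBM} th.~3.1.1), and put $\mathbb H=H_k$.

Let $Y$ be the closure of $U$ in the projective scheme of finite flat subgroups of $B'$, and $\tilde B\subset H_Y$ the universal subgroup. The quotient $H_Y/\tilde B$ defines a morphism $\widehat Y\to\M(\mathbb H)$, and $\widehat Y_\eta=\D$.

Suppose that its generic fibre extends to $\Spf R$. Then $H_Y/\tilde B$ is the pullback of a $p$-divisible group $H'$ over $R$. Since $\O(\widehat Y)=R$, the quotient map descends to an isogeny $H\to H'$. Its kernel $N$ is finite flat, and $B\to N$ is an isomorphism over $U$. As the closed point has codimension two, $B\to N$ is an isomorphism. So $B\to B'$ is a closed immersion, a contradiction.
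\end{proof}

\subsection{Normal bases: extension after a blow-up}

\begin{theo}\label{blowup}
Let $\M$ carry a positive aperture and admit a morphism $j:\M\to\mathbb P^m_W$ with $j^*\O(1)$ positive; this holds in all the cases of example \ref{ex}. Let $\X=\Spf A$ be normal and $f:\X_\eta\to\M_\eta$. Then there is a projective birational morphism $Y\to\Spec A$, which is an isomorphism over $A[1/p]$, such that $f$ extends to $\widehat Y\to\M$.
\end{theo}
\begin{proof}
We may assume that $A$ is a domain, so that $\X_\eta$ is normal and connected. The case of dimension zero is trivial; let $\dim\X_\eta=n+1$. We may assume that the coordinate $x_0$ of $\mathbb P^m$ does not vanish identically along $jf$. It suffices to prove that each meromorphic function $\phi=(x_i/x_0)\circ jf$ belongs to $\Frac A$.

Indeed, $jf$ then comes from a rational map on $\Spec A$. This map is regular on $\Spec A[1/p]$, whose completed local rings at closed points are those of $\X_\eta$ (\cite{dJ} 7.1.9). Let $Y$ be the normalized closure of its graph. Theorem \ref{crit} applies to $\widehat Y$ with $\L=j^*\O(1)$.

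{\it Step 1: charts at the boundary.} Let $\mathfrak a\ni p$ be an ideal of definition, and let $t\neq0$ be one of a finite set of generators. Put $B=A[\mathfrak a/t]$ and $J=B\cap pB[1/t]$. The $k$-algebra $B/(J,t)$ is of finite type and of dimension at most $n$. So it is finite over $k[v_1,\dots,v_n]$ for some $v_i\in B$.

For large $l$ we have $J\subset tB[p/t^l]$. Hence the $t$-adic completion $B_l$ of $B[p/t^l]$ is finite over the $t$-adic completion $D_l$ of the regular ring $W[t,z,v_1,\dots,v_n]/(t^lz-p)$. On generic fibres we obtain a finite morphism
$$U_l\longrightarrow V_l=\{|p|^{1/l}\le|t|<1\}\times\mathbb B^n,$$
where $U_l$ is open in $\X_\eta$ and $\mathbb B^n$ is the closed unit polydisc. Both spaces have pure dimension $n+1$. Let $\Delta\subset V_l$ be the image of $\{x_0=0\}$. Let $\psi$ be a coefficient of the characteristic polynomial of $\phi$. It is meromorphic on $V_l$ and holomorphic outside $\Delta$.

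{\it Step 2: the generic annulus.} Let $k'$ be an algebraic closure of $k(v_1,\dots,v_n)$, and $K'=W(k')[1/p]$. The Teichm\"uller lifts of the $v_i$ define a morphism to $V_l$ from the annulus $\A'=\{|p|^{1/l}\le|t|<1\}$ over $K'$. It preserves the Gauss norms of functions at each radius. We claim that, for large $l$, $\A'$ avoids $\Delta$ and $\psi$ is bounded on $\A'$.

Let $\mathcal R$ be the bounded Robba ring over $K'$ in the variable $t$. It is a henselian discretely valued field with residue field $k'((t))$, and it contains $D_l$. So $B_l\otimes_{D_l}\mathcal R$ is a product of finite extensions of $\mathcal R$. By Epp's theorem \cite{Epp}, after a finite extension of $K'$, a uniformizer $\pi'$ of $K'$ is a uniformizer of each factor. Each factor is then generated by a lift $T$ of a uniformizer of its residue field, and the minimal polynomial $Q$ of $T$ has Eisenstein reduction.

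For large $N$, the coefficients of $Q$ lie in $R_N=\O_{K'}[[t,z]]/(t^Nz-\pi')$. Moreover the non-leading ones are divisible by $t$, and the constant one is $t$ times a unit. Hence $t$ is a unit times $T^{\deg Q}$ in $R_N[T]/Q$, and
$$R_N[T]/Q\simeq\O_{K'}[[T,z']]/(T^{N\deg Q}z'-\pi').$$
So, near the boundary, $U_l\times_{V_l}\A'$ is a finite disjoint union of annuli.

Apply theorem \ref{annulus} over $K'$. Near the boundary, $jf$ sends each of these annuli into a residue polydisc of $\mathbb P^m$. It is thus given there by bounded homogeneous coordinates, one of which is $1$. The coordinate $x_0$ is not identically zero, since no non-zero function vanishes identically along $\A'$. A non-zero bounded function has a bounded inverse near the boundary. This proves the claim.

{\it Step 3: Weierstrass preparation.} Let $r<1$ lie in $p^\Q$. Over $\widehat{\overline K}_0$, line bundles on $\{|p|^{1/l}\le|t|\le r\}\times\mathbb B^n$ are trivial (\cite{vdP} th.~3.25). So the polar divisor of $\psi$ has there an equation $h=\sum_ih_i(v)t^i$. It is a unit along $\A'$, so one term dominates strictly at all radii. Dividing by a monomial, we may assume $|h_0|=1$ and $|h-h_0|<1$.

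The reduction $\bar h_0$ does not depend on $r$, up to a scalar. After a change of the variables $v_i$ it is monic in $v_1$. By Weierstrass preparation, $h$ is a unit times a unique monic polynomial $w$ in $v_1$ with power-bounded coefficients (take $w=1$ if $n=0$). By uniqueness, $w$ is independent of $r$ and Galois invariant. Hence $w\in\O^+(V_l)=D_l$.

The function $w\psi$ is holomorphic on $V_l$ and bounded on $\A'$, hence bounded. Thus $\psi\in\Frac D_l$. Since this holds for all the coefficients, there is a non-zero $w'\in D_l$ such that $w'\phi$ is integral over $D_l$. Then $w'\phi\in\O^+(U_l)$.

{\it Step 4: algebraization.} Choose $l$ suitable for all the generators $t$. Let $Y_1$ be the normalized blow-up of $\mathfrak a\cdot(pA+\mathfrak a^l)$. Its completion is normal, with generic fibre $\X_\eta$. It is covered by affine opens whose generic fibres are either affinoid or of the form $U_l$. On each of them $\phi$ is a quotient of two functions, the denominator being a non-zero-divisor. So the pairs $(a,b)$ with $a=b\phi$ form a non-zero coherent subsheaf of $\O_{\widehat Y_1}^2$. By Grothendieck's existence theorem it comes from a subsheaf of $\O_{Y_1}^2$. The latter has a non-zero global section, because $Y_1\to\Spec A$ is birational. Hence $\phi\in\Frac A$.
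\end{proof}

\begin{coro}
Let $\M$ be a Rapoport--Zink space. Let $\X$ be regular, with $p\notin\mathfrak m_x^p$ at each closed point $x$. Then every morphism $\X_\eta\to\M_\eta$ extends to $\X$.
\end{coro}
\begin{proof}
Apply theorem \ref{blowup} to $A=\widehat\O_{\X,x}$. The composite $\widehat Y\to\M\to\mathcal A_g$ of example \ref{ex} is algebraic. It defines a morphism to $\mathcal A_g$ on an open of $\Spec A$ which contains $\Spec A[1/p]$ and all points of codimension one.

Over a regular local ring of dimension at least two and residue characteristic $p$ with $p\notin\mathfrak m^p$, abelian schemes extend from the punctured spectrum (\cite{VZ} cor.~4). This condition passes to localizations at primes containing $p$. Polarizations and level structures extend by normality. So our morphism extends to $\Spec A$. The pullback of the Hodge bundle of $\mathcal A_g$ then satisfies condition (3) of theorem \ref{crit}.
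\end{proof}

\begin{question}
Does theorem \ref{blowup} hold for every $\M$ with a positive aperture, without the morphism $j$?
\end{question}

\end{document}
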